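\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\F}{\mathfrak F}
\newcommand{\cR}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.} }

\title[Zero-cycles and Grothendieck's conjecture]
{On Grothendieck's Conjecture about Principal Homogeneous Spaces:
Zero-Cycles over Ramified Regular Local Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

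\begin{document}

\begin{abstract}
Let $G$ be any reductive group scheme over any regular local ring $R$.
We prove that a generically trivial $G$-torsor is trivialized by finite
\'etale $R$-algebras of coprime degrees, and that it comes from a
generically trivial torsor under the simply connected group $G^{sc}$.
We deduce an injectivity theorem for functors with transfers. We also
deduce Grothendieck's conjecture, in every dimension and every residue
characteristic, for groups whose simple factors are classical, of type
$G_2$, or generically quasi-split and not of type $E_8$.
\end{abstract}

\maketitle

Let $R$ be a regular local ring with field of fractions $K$, and let $G$
be a reductive group scheme over $R$. The conjecture of Grothendieck and
Serre says that a $G$-torsor over $R$ which is trivial over $K$ is trivial.

Zainoulline \cite{Za} proved that $\F(R)\to\F(K)$ is injective for a class
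of functors with transfers, when $R$ is a local ring of a smooth variety
over an infinite field. He deduced the conjecture for special linear and
special unitary groups. The conjecture is now known for all $G$ if $R$
contains a field \cite{FP,Pa1} or is unramified \cite{Liu}; the latter
result followed \cite{Ce,CF,Pa4}. For ramified $R$ the literature covers
tori \cite{CTS}, $\mathrm{PGL}_n$ \cite{Gr} and rings of small dimension:
all groups in dimension one \cite{Gu1}, certain classical groups in low
dimensions \cite{BFP}, and quasi-split groups in dimension two \cite{Gu2}.
The theorem of \cite{Za} cannot be extended to ramified rings as it
stands, because $K_3(R)\to K_3(K)$ need not be injective \cite{OA}.

Our first two results put no condition on $R$ or on $G$.

\begin{thmA}[Zero-Cycles]
Let $E$ be a $G$-torsor over $R$. The greatest common divisor of the
degrees of the finite \'etale $R$-algebras trivializing $E$ equals that of
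the degrees of the finite field extensions of $K$ trivializing $E_K$. In
particular, a generically trivial torsor is trivialized by finitely many
finite \'etale algebras whose degrees have greatest common divisor $1$.
\end{thmA}

\begin{thmB}[Reduction to Simply Connected Groups]
Every generically trivial $G$-torsor over $R$ is induced from a
generically trivial torsor under the simply connected cover $G^{sc}$ of
the derived group of $G$.
\end{thmB}

Theorem A says that no invariant with transfers can detect a
counterexample to the conjecture (section 2). Together the two theorems
give the following (section 3).

\begin{thmC}
Suppose that each simple factor of $G_K^{ad}$ is classical, or of type
$G_2$, or quasi-split and not of type $E_8$. Then every generically
trivial $G$-torsor over $R$ is trivial.
\end{thmC}

Thus $G_2$ and the quasi-split groups of types ${}^{3,6}D_4$, $F_4$,
$E_6$, $E_7$ are covered in residue characteristics $2$ and $3$ as well.
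We do not prove the whole conjecture. The groups left over are those with
a factor of type $E_8$, or with a factor of type ${}^{3,6}D_4$, $F_4$,
$E_6$ or $E_7$ which is not quasi-split over $K$. For them we obtain
Theorems A and B, which reduce the conjecture to a question of Serre
about simply connected groups over fields (see 3.1).

The plan of moving a rational point to finite covers and then descending
is that of Panin \cite{Pa2}, who used resolution of singularities. We use
models with complete intersection singularities instead. Their
construction combines MacLane's key polynomials (compare \cite{NS}), toric
re-embeddings in the style of Teissier and Tevelev \cite{Te,Tv}, and the
closure of a set of polynomials under division familiar from the
Cohen--H\"ormander algorithm. Popescu \cite{Po2} has related results for
valuation rings. Lifting to a henselian smooth ring is Hoobler's trick
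\cite{Ho}. The purity theorem of section 4 is due to Panin \cite{Pa3} for
rings containing a field.

\section*{Agreements}

Throughout, $R$ is a regular local ring, $k$ is its residue field and $K$
is its field of fractions. We say that $R$ is of \emph{arithmetic type}
if it is essentially of finite type over $\Z$. The proofs in sections
1--4 are given for such $R$. Section 5 removes this assumption from every
statement except the Moving Lemma.

Reductive groups have connected fibres. Trialitarian groups of type $D_4$
are not counted as classical. A scheme is \emph{lci} if all its local
rings are complete intersections. An lci closed subscheme of a regular
scheme is regularly embedded. We use Chow groups over a regular base as
in \cite[20.1]{Fu}.

\section{The Case of a Smooth Projective Scheme}

Let $P$ be a connected smooth projective $R$-scheme of relative dimension
$n$, and let $U\subset P$ be an open subscheme with $U_k$ dense in $P_k$.
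An \emph{\'etale cycle in $U$} is the class in $\CH^n(P)$ of the
push-forward of $[\Spec T]$ along an $R$-morphism $\Spec T\to U$, where
$T$ is finite \'etale over $R$.

\begin{theorem}[Moving Lemma]
Let $R$ be of arithmetic type. Then
\begin{itemize}
\item[(a)] $\CH^n(P)$ is generated by the \'etale cycles in $U$;
\item[(b)] $\CH^c(P)=0$ for $c>n$.
\end{itemize}
\end{theorem}

Applying (a) to the closure of a zero-cycle on $P_K$ and taking degrees
over $K$, we get:

\begin{corollary}\label{index}
If $P_K$ has a zero-cycle of degree $d$, then there are finite \'etale
$R$-algebras $T_i$ and integers $m_i$ with $U(T_i)\ne\varnothing$ and
$\sum m_i[T_i:R]=d$.
\end{corollary}

Subsection 1.1 contains a lemma on valuations, 1.2 constructs lci models,
and 1.3 proves the theorem.

\subsection{Division Lemma}

Let $L=M(\theta)$ be a simple field extension and let $w$ be a valuation
of $L$, of any rank. Extend $w$ to an algebraic closure of $L$. For
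$f\in M[z]$ write $w(f)=w(f(\theta))$. If $f$ is not constant, put
$$\delta(f)=\max\{w(\theta-b): f(b)=0\}.$$

\begin{lemma}\label{division}
Let $Q,f\in M[z]$ be non-constant, with $Q$ monic and $Q(\theta)\ne0$.
Write $f=\sum f_jQ^j$ with $\deg f_j<\deg Q$, and assume that
$\delta(f_j)<\delta(Q)$ for every non-constant $f_j$. Put
$m=\min_j w(f_jQ^j)$. Then $w(f)=m$ if $\delta(f)\le\delta(Q)$, and
$w(f)>m$ otherwise.
\end{lemma}

\begin{proof}
Put $\delta=\delta(Q)$ and choose a root $a$ of $Q$ with
$w(\theta-a)=\delta$. For a nonzero polynomial $g=\sum c_i(z-a)^i$ over
$\overline M$, let $u(g)=\min_i(w(c_i)+i\delta)$, and let $d(g)$ be the
largest $i$ attaining this minimum. By Gauss's lemma $u$ and $d$ are
additive on products. We have $u(z-b)=\min(\delta,w(\theta-b))$.
Moreover $d(z-b)=1$ if $w(\theta-b)\ge\delta$, and $d(z-b)=0$ otherwise.
So for non-constant $g\in M[z]$ we have $u(g)\le w(g)$, with equality
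exactly when $\delta(g)\le\delta$. Also $d(g)=0$ exactly when
$\delta(g)<\delta$.

Hence for $f_j\ne0$ we have $u(f_jQ^j)=w(f_jQ^j)$, and the numbers
$d(f_jQ^j)=j\,d(Q)$ are distinct. Among the terms with $u(f_jQ^j)=m$, the
one with the largest $d$ cannot be cancelled. Thus $u(f)=m$, and the
lemma follows.
\end{proof}

\subsection{Complete Intersection Models}

Let $\Lambda$ be a prime field or $\Z_{(p)}$, and let $L$ be a finitely
generated extension of its field of fractions. Consider a finite family
$y=(y_i)_{i\in I}$ in $L^*$ which generates $L$. If $\Lambda=\Z_{(p)}$,
we require it to have a distinguished member $y_0=p$; if $\Lambda$ is a
field, all mentions of $y_0$ and $Y_0$ below are to be ignored. Let
$\cR\subset\Lambda[Y_i^{\pm1}]$ be a finite set of nonzero Laurent
polynomials which vanish at $y$ and whose nonzero coefficients are units.

A valuation $w$ of $L$ gives $Y_i$ the weight $w(y_i)$. The
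\emph{initial form} of $F\in\cR$ is the sum of its terms of least weight.
We call $(y,\cR)$ a \emph{presentation} of $L$ if, for every $w$ which is
non-negative on $\Lambda$, there is a subset $\cR_w\subset\cR$ such that:

\begin{itemize}
\item[\bf P1.] $\cR_w$ and $Y_0-p$ generate the kernel of
$\Lambda[Y_i^{\pm1}]\to L$.
\item[\bf P2.] For every algebraically closed field $\Omega$ over
$\Lambda$, the common zeros of the initial forms of $\cR_w$ have
codimension at least $|\cR_w|$ in every fibre of
$Y_0\colon(\Omega^*)^I\to\Omega^*$ (in $(\Omega^*)^I$ itself if $\Lambda$
is a field).
\end{itemize}

\begin{lemma}\label{presentation}
For every finite set $S\subset L^*$ there is a presentation of $L$ in
which all elements of $S$ are Laurent monomials in the $y_i$.
\end{lemma}

\begin{proof}
We use induction on the length of a tower of simple extensions. If $L$ is
the field of fractions of $\Lambda$, write each $s\in S$ as $up^e$ with
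$u\in\Lambda^*$, and take a variable $Y_s$ with the relation $Y_s-uY_0^e$.
If $\Lambda$ is a field, take the relation $Y_s-s$.

Now let $L=M(\theta)\ne M$, and assume the lemma for $M$. If $\theta$ is
algebraic, let $\Pi$ be its minimal polynomial.

\step{I} We construct a finite set $\Sigma\ni z$ of monic irreducible
polynomials in $M[z]$, of degree less than $\deg\Pi$ in the algebraic
case. Start with $z$ and enough polynomials to write each $s\in S$ as an
element of $M^*$ times a Laurent monomial in the $f(\theta)$,
$f\in\Sigma$. Let $\Sigma^+$ be $\Sigma\cup\{\Pi\}$ in the algebraic case
and $\Sigma$ otherwise. We enlarge $\Sigma$ so that:

\begin{quote}
if $Q\in\Sigma$, $f\in\Sigma^+$ and $\deg f\ge\deg Q$, then all monic
irreducible factors of the nonzero coefficients $f_j$ of the expansion
$f=\sum f_jQ^j$ belong to $\Sigma$.
\end{quote}

This is done by descending induction on $\deg Q$. The pairs with
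$\deg Q=d$ add only polynomials of degree less than $d$, so the process
stops.

Choose a presentation of $M$ in which the constants used for $S$, and the
leading coefficients of all these $f_j$, are monomials. Add to it the
elements $y_f=f(\theta)$ for $f\in\Sigma$. Each nonzero $f_j$ is then
represented by a monomial $[f_j]$ in the old variables and in the $Y_g$
with $\deg g<\deg Q$. The $Y_g$ occur in it with non-negative exponents.
For all pairs $(f,Q)$ as above with $f\neq Q$, add the relation
$$F_{f,Q}=Y_f-\sum\nolimits_j[f_j]\,Y_Q^j ,$$
where $Y_\Pi$ means $0$. Nothing so far depends on a valuation.

\step{II} Fix $w$. Among the elements of $\Sigma$ with the largest
$\delta$, choose one of least degree. Repeat this with the elements of
$\Sigma$ of smaller degree than the one just chosen, and so on. In reverse
order we obtain $Q_1,\dots,Q_r$ with $1=\deg Q_1<\dots<\deg Q_r$. For
$f\in\Sigma$ they satisfy
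$$\deg f<\deg Q_i\ \Rightarrow\ \delta(f)<\delta(Q_i),\qquad
\deg f<\deg Q_{i+1}\ \Rightarrow\ \delta(f)\le\delta(Q_i),$$
where we put $\deg Q_{r+1}=\infty$. Let $\cR_w$ consist of the relations
chosen for $w|_M$, together with:
\begin{itemize}
\item[(i)] $F_{f,Q_i}$ for $f\in\Sigma$, $f\ne Q_i$ and
$\deg Q_i\le\deg f<\deg Q_{i+1}$;
\item[(ii)] $F_{Q_{i+1},Q_i}$ for $i<r$;
\item[(iii)] $F_{\Pi,Q_r}$ in the algebraic case.
\end{itemize}
There are $|\Sigma|-1$ new relations in the transcendental case and
$|\Sigma|$ in the algebraic case.

\step{III} We check {\bf P1}. The relations for $M$ define a subring
$B\subset M$. The relations (i) and (ii) eliminate all the new variables
except $Y_{Q_1}$. They leave the ring $B[Q_1]\subset M[z]$, in which $Y_f$
equals $f$. The relation (iii) becomes $\Pi$, a monic polynomial in $Q_1$
over $B$, so the quotient by it is free over $B$ and embeds in $L$. In
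both cases we get a subring of $L$, and this remains true after inverting
the $Y_f$.

\step{IV} We check {\bf P2}. By the construction of $\Sigma$,
Lemma~\ref{division} applies to all the expansions in (i)--(iii). It shows
that the initial form of (i) contains the term $Y_f$. It also shows that
the initial forms of (ii) and (iii) have the shape
$-\sum_{j\in J}[f_j]Y_{Q_i}^j$ with $J\neq\varnothing$.

Fix values in $\Omega^*$ for the old variables, and solve in order of
increasing degree. Once the variables of degree less than $\deg Q_i$ are
known, the $[f_j]$ are nonzero constants. So (ii) or (iii) leaves finitely
many values for $Y_{Q_i}$, and then (i) determines the remaining variables
of degree less than $\deg Q_{i+1}$. The only variable left free is
$Y_{Q_r}$ in the transcendental case. Thus the codimension grows by at
least the number of new relations.
\end{proof}

\begin{lemma}\label{model}
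Let $Z\subset\PP^N_\Lambda$ be an integral closed subscheme which
dominates $\Spec\Lambda$. Then there is a projective birational morphism
$Y\to Z$ with $Y$ integral and lci.
\end{lemma}

\begin{proof}
Let $L$ be the function field of $Z$. Choose a presentation in which the
ratios of the nonzero homogeneous coordinates are monomials. Let
$\mathcal M$ be the finite set consisting of these monomials, of $1$ and
$Y_0$, and of all monomials occurring in $\cR$. Choose a smooth projective
toric $\Lambda$-scheme $X\supset\Gm^I$ whose fan is so fine that on each
affine toric chart the elements of $\mathcal M$ are totally ordered by
divisibility. Let $Y$ be the closure in $X$ of the point
$y\colon\Spec L\to\Gm^I$. The choice of the fan gives a morphism $Y\to Z$,
which is projective and birational.

Let $x\in Y$, and choose a valuation $w$ of $L$ with centre $x$. There is
a toric chart
$\Spec\Lambda[t_1,\dots,t_s,t_{s+1}^{\pm1},\dots,t_{|I|}^{\pm1}]$
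on which $x$ lies in the closed stratum $t_1=\dots=t_s=0$. Then $w(t_i)>0$
for $i\le s$ and $w(t_i)=0$ for $i>s$. Divide each $F\in\cR_w$ by one of
its monomials of least weight. The result $F'$ is regular on the chart,
and its restriction to the closed stratum is the initial form of $F$
divided by that monomial. The monomial $Y_0$ is regular on the chart too.

Consider in the regular local ring $\mathcal O=\mathcal O_{X,x}$ the
sequence
$$(F')_{F\in\cR_w},\quad Y_0-p,\quad t_1,\dots,t_s .$$
We claim that it generates an ideal of height equal to its length. If
$w(p)>0$, then $Y_0\in(t_1,\dots,t_s)$, so we may replace $Y_0-p$ by $p$
and use {\bf P2} in characteristic $p$. If $w(p)=0$, then $x$ lies over
$\mathbb Q$ and $Y_0$ does not involve $t_1,\dots,t_s$; we use {\bf P2} in
characteristic $0$ for the fibre $Y_0=p$. If $\Lambda$ is a field, the
claim is {\bf P2} itself.

So the sequence is regular in any order. Therefore
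$\mathcal O'=\mathcal O/((F')_F,\,Y_0-p)$ is a complete intersection and
$t_1\cdots t_s$ is not a zero divisor in it. By {\bf P1} the ring
$\mathcal O'[1/t_1\cdots t_s]$ embeds in $L$. Hence
$\mathcal O'=\mathcal O_{Y,x}$.
\end{proof}

\subsection{The Proof of the Moving Lemma}

Fix a prime $\ell$. For $c\ge n$, let $A^c(P)$ be
$\CH^c(P)\otimes\Z_{(\ell)}$, taken modulo the \'etale cycles in $U$ when
$c=n$. It is enough to show that $A^c(P)=0$ for every $\ell$. If we use
the open set $U\times\PP^N$, the projection induces a map
$A^{c+N}(P\times\PP^N)\to A^c(P)$.

\step{I} An integral closed subscheme $\Gamma\subset P$ is a localization
of an open part of a scheme $Z$ as in Lemma~\ref{model}. So $[\Gamma]$ is
the push-forward of $[Y]$ for an lci closed subscheme
$Y\subset P\times\PP^N$ with $N\geq1$. It therefore suffices to prove the
following for all $(P,U)$ with $n\ge1$: if $Y\subset P$ is lci of pure
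codimension $c\ge n$, then $[Y]=0$ in $A^c(P)$. We use induction on
$e=\dim Y_k$. The case $e=-1$, where $Y$ is empty, is trivial.

\step{II} Let $\beta\colon P'\to P$ be the blow-up of $Y$. Since $Y$ is
regularly embedded, $P'$ is lci and the exceptional divisor $D$ is a
$\PP^{c-1}$-bundle over $Y$. Hence
$$\dim P'_k\le\max(n,\,e+c-1).$$
Choose a very ample class $H$ on $P$ such that $H'=\beta^*H-D$ is very
ample on $P'$. The push-forward $\beta_*(D^j)$ is $0$ for $0<j<c$ and is
$(-1)^{c-1}[Y]$ for $j=c$. So
\begin{equation}\tag{$*$}
\beta_*(H'^{\,c})=H^c-[Y]\quad\text{in }\CH^c(P).
\end{equation}

\step{III} We use the following form of Bertini's theorem. Given finitely
many closed points of $\PP^N_k$ and a smooth locally closed subscheme of
$\PP^N_k$, there is a hypersurface of degree prime to $\ell$ which misses
the points and meets the subscheme transversally. For infinite $k$ a
general hyperplane will do. For finite $k$ such hypersurfaces exist in all
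large degrees \cite[Theorem 1.2]{Poo}. Their equations lift to $R$.

Embed $P'$ by $H'$ and cut it successively by $c$ such hypersurfaces. At
each step we avoid a closed point on every irreducible component of the
current intersection and of its closed fibre. We obtain an lci subscheme
$Y'\subset P'$ of pure codimension $c$ with
$$[Y']=a\,H'^{\,c},\quad \ell\nmid a,\qquad
\dim Y'_k\le\max(n-c,\,e-1).$$

Suppose that $c=n$ and $e\le0$. Then $P'$ is smooth over $R$ along the
open set $O=\beta^{-1}(U_k\setminus Y)$ of $P'_k$, and
$\dim(P'_k\setminus O)\le n-1$. In this case we also require the
hypersurfaces to lower the dimension of the current intersection with
$P'_k\setminus O$, and to be transversal to the current intersection with
$O$. Then $Y'_k$ is a transversal intersection contained in $O$. So $Y'$
is finite \'etale over $R$ and maps to $U$.

\step{IV} Apply step III with empty centre, so that $P'=P$. The resulting
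scheme is empty if $c>n$, and is finite \'etale and contained in $U$ if
$c=n$. Hence $H^c=0$ in $A^c(P)$.

Now let $e\ge0$. By $(*)$ it remains to see that $\beta_*[Y']=0$ in
$A^c(P)$. If $c=n$ and $e=0$, this class is an \'etale cycle in $U$. In
all other cases $\dim Y'_k<e$. Embed $P'$ in some $P\times\PP^N$ and apply
the induction hypothesis to $Y'$. \qed

\section{The Case of a Principal Homogeneous Space}

Let $\F$ be a covariant functor from $R$-algebras to abelian groups. We
consider the following axioms.

\begin{itemize}
\item[\bf TE.] (existence) For each finite \'etale $R$-algebra $T$ there
is a homomorphism $\Tr\colon\F(T)\to\F(R)$.
\item[\bf TD.] (degree) $\Tr(\alpha_T)=[T:R]\,\alpha$ for all
$\alpha\in\F(R)$.
\item[\bf PR.] (properness) For each $\alpha\in\F(R)$ there is a pair
$(P,U)$ as in section 1 with two properties. First, $\alpha_T=0$ for every
finite \'etale $T$ with $U(T)\ne\varnothing$. Second, if $\alpha_K=0$,
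then $P_K$ has a zero-cycle of degree one.
\end{itemize}

\begin{theorem}[Functors with Transfers]
If $\F$ satisfies {\bf TE}, {\bf TD} and {\bf PR}, then $\F(R)\to\F(K)$ is
injective.
\end{theorem}

\begin{proof}
Let $\alpha_K=0$. Take $T_i$ and $m_i$ from Corollary~\ref{index} with
$d=1$. Then $\alpha=\sum m_i\Tr(\alpha_{T_i})=0$.
\end{proof}

Here {\bf PR} takes the place of the continuity, homotopy and extension
axioms of \cite{Za}; we do not claim that it follows from them. By the
next lemma, it holds whenever the vanishing of $\alpha$ amounts to the
triviality of a torsor under a reductive group. This is so in all the
applications of \cite{Za}.

\begin{lemma}\label{compact}
Every $G$-torsor $E$ is an open subscheme, dense in each fibre, of a
smooth projective $R$-scheme.
\end{lemma}

\begin{proof}
We use the standard toroidal compactification; compare \cite[6.2]{BK}.

\step{I} Since $R$ is normal and local, there is a connected finite Galois
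extension $R'/R$ over which $G$ splits and $E$ is trivial
\cite[XXIV, 4.1]{SGA}. Let $G_0$ be the split form of $G$ over $\Z$, with
a pinning and maximal torus $T_0$. The descent datum of $E$ on $G_{0,R'}$
is composed of translations, inner automorphisms, and elements of a finite
group $\Delta$ of pinned automorphisms. By Galois descent it is enough to
find a smooth projective $\Z$-scheme $\overline G_0$, containing $G_0$ as a
fibrewise dense open subscheme, to which these three actions extend.

\step{II} Let $W$ be the Weyl group. Choose a smooth projective
$W\rtimes\Delta$-invariant fan which refines the fan of Weyl chambers
\cite{CHS}. It is the normal fan of an invariant lattice polytope. Let $V$
be the direct sum of the Weyl modules whose highest weights are the
dominant vertices of this polytope. The polytope is then the convex hull
of the weights of $V$, and $\Delta$ acts on $V$ compatibly with $G_0$.

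Let $X$ be the wonderful compactification of $G_0^{ad}$ over $\Z$
\cite{Li}. It has an open cell $U^-\times\mathbb A^r\times U^+$ whose
translates cover $X$. Here $U^\pm$ are opposite maximal unipotent
subgroups, and $\mathbb A^r$ is the toric scheme of a Weyl chamber.

The morphism $G_0\to X\times\PP(\operatorname{End}V)$ is quasi-finite. Let
$\overline G_0$ be the normalization of the closure of its image in the
function field of $G_0$. It is projective, it contains $G_0$ as an open
subscheme, and the three actions extend to it. By equivariance, the
preimage of the open cell is $U^-\times\overline T_0\times U^+$, where
$\overline T_0$ is the toric scheme given by the cones of our fan that lie
in the chamber. This preimage is smooth, it meets $G_0$ in a fibrewise
dense subset, and its translates cover $\overline G_0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The second number in the theorem clearly divides the first. For the
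converse, apply Corollary~\ref{index} with $U=E$ and with $P$ given by
Lemma~\ref{compact}.
\end{proof}

\section{Applications}

Besides Theorem C, we obtain the results of \cite{Za} with no condition on
$R$, on its residue field, or on the invertibility of $2$.

\begin{corollary}[Linear, Unitary and Torsion Cases]\label{cases}
Let $d\ge0$.
\begin{itemize}
\item[(a)] For an Azumaya $R$-algebra $\A$ the map
$$R^*/\Nrd(\A^*)(R^*)^d\longrightarrow K^*/\Nrd(\A_K^*)(K^*)^d$$
is injective.
\item[(b)] Let $\A$ be an Azumaya algebra with a unitary involution over
$R$, with centre $C$. Then the map
$$\mathrm U(C)/\Nrd(\mathrm U(\A))\,\mathrm U(C)^d\longrightarrow
\mathrm U(C_K)/\Nrd(\mathrm U(\A_K))\,\mathrm U(C_K)^d$$
is injective.
\end{itemize}
\end{corollary}

Corollary~\ref{index} also gives a conjecture of Colliot-Th\'el\`ene,
which is proved in \cite{PG} for unramified rings in which $2$ is
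invertible.

\begin{corollary}[Quadratic Case]\label{quad}
A nonsingular quadratic form over $R$ which is isotropic over $K$ has a
unimodular isotropic vector over $R$.
\end{corollary}

\subsection{Descent from Extensions of Coprime Degrees}

We use three known results.

\begin{itemize}
\item[\bf D1.] (Black \cite{Bl}) Let $H$ be a simply connected or adjoint
semisimple group over a field of characteristic different from $2$.
Suppose that $H$ has no factor of type $E_8$, and that its exceptional
factors other than $G_2$ are quasi-split. Then an $H$-torsor with a
zero-cycle of degree one is trivial.
\item[\bf D2.] (Liu \cite{Liu}) A generically trivial torsor under a
reductive group scheme over an unramified regular local ring is trivial.
\item[\bf D3.] (\cite{St}, see also \cite[2.1]{BC}) Let $(B,I)$ be a
henselian pair. Finite \'etale algebras over $B$ and over $B/I$ correspond
to each other. Points of smooth affine $B$-schemes lift from $B/I$ to $B$.
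For a smooth affine $B$-group $H$, the map $H^1(B,H)\to H^1(B/I,H)$ is
bijective.
\end{itemize}

\begin{lemma}\label{descent}
Let $R$ have mixed characteristic $(0,p)$. Let $G=G'\times G''$ be simply
connected or adjoint. Suppose that the simple factors of $G'_K$ are
classical or of type $G_2$, and that $G''$ is quasi-split over $R$ and has
no factor of type $E_8$. Then every generically trivial $G$-torsor $E$ is
trivial.
\end{lemma}

\begin{proof}
Write $R=B_0/I$, where $B_0$ is a local ring of a polynomial algebra over
$\Z_{(p)}$. Let $B$ be the henselization of $B_0$ along $I$. It is an
unramified regular local ring with $B/IB=R$, and its field of fractions
$\widetilde K$ has characteristic $0$.

The automorphism group of a split semisimple group is smooth and affine.
So by {\bf D3} the groups $G'$, $G''$ and the torsor $E$ lift to
$\widetilde G'$, $\widetilde G''$ and $\widetilde E$ over $B$. A Borel
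subgroup of $G''$ lifts as well, because it is a point of an affine open
part of the smooth scheme of Borel subgroups. The rings $R$ and $B$ are
normal and have the same finite \'etale covers. Hence the Galois action on
the Dynkin diagram has the same image over $K$ and over $\widetilde K$. So
$\widetilde G'\times\widetilde G''$ satisfies the hypotheses of {\bf D1}
over $\widetilde K$.

By Theorem A, $E$ has points over finite \'etale algebras $T_i$ whose
degrees have greatest common divisor $1$. Lift $T_i$ to a finite \'etale
$B$-algebra $\widetilde T_i$. It is henselian along $I$, so the point of
$E$ lifts to a point in $\widetilde E(\widetilde T_i)$. Thus
$\widetilde E_{\widetilde K}$ has a zero-cycle of degree one, and it is
trivial by {\bf D1}. By {\bf D2} the torsor $\widetilde E$ is trivial, and
hence so is $E$.
\end{proof}

\begin{remark}
Serre asked whether a torsor with a zero-cycle of degree one is trivial.
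The proof above and Theorem B show the following, for any $G$. The
conjecture holds for $G$ if the answer is positive for all simply
connected groups of the Dynkin type of $G$ over fields of characteristic
$0$. We make no claim about that answer for the remaining exceptional
types.
\end{remark}

\subsection{The Proof of Theorem C}

If $R$ contains a field, the theorem is known \cite{FP,Pa1}. So let $R$
have mixed characteristic. By Theorem B, which is proved in section 4, we
may assume that $G$ is simply connected. Since $R$ is normal, the simple
factors of $G_K$ come from factors of $G$. Write $G=G'\times G''$, where
$G'$ collects the classical factors and those of type $G_2$. By
Lemma~\ref{descent} it is enough to show that $G''$ is quasi-split over
$R$.

The group $G''$ is the twist of its quasi-split inner form $H$ by an
$H^{ad}$-torsor $E'$. As $G''_K$ is quasi-split, $E'_K$ reduces to a Borel
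subgroup of $H^{ad}_K$. The maximal torus of this Borel subgroup is
quasi-trivial, so $E'_K$ is trivial by Hilbert's Theorem 90.
Lemma~\ref{descent}, applied to $H^{ad}$, shows that $E'$ is trivial. \qed

\subsection{The Proofs of the Corollaries}

For Corollary~\ref{cases}(a), consider the homomorphism
$$\mathrm{GL}_{1,\A}\times\Gm\to\Gm,\qquad(a,c)\mapsto\Nrd(a)c^d .$$
Its kernel is an extension of $\Gm$ by $\mathrm{SL}_{1,\A}$, so it is
reductive of type $A$. The fibre over a unit is a torsor under this
kernel, and Theorem C applies to it. For (b), replace $\mathrm{GL}_{1,\A}$
by the unitary group of $\A$, and $\Gm$ by the norm one torus of $C/R$.

For Corollary~\ref{quad}, the projective quadric of the form is smooth
over $R$. By Corollary~\ref{index} it has a point over a finite \'etale
algebra of odd degree. Springer's theorem holds for such extensions of
semilocal rings \cite{GN}, so the form is isotropic over $R$. \qed

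\section{Purity for Homomorphisms to Tori}

In this section we prove Theorem B. It follows from the next result, in
which $G$ is any reductive group.

\begin{theorem}[Purity]
Let $K$ have characteristic $0$, and let $\mu\colon G\to S$ be a
homomorphism to an $R$-torus. Suppose that $t\in S(K)$ lies in
$S(R_v)\,\mu(G(K))$ for every prime $v$ of height one. Then
$t\in S(R)\,\mu(G(K))$.
\end{theorem}

We use the norm principle of Gille and Merkurjev \cite{Gi,Me} in the
following form. If $L/K$ is a finite extension and $g\in G(L)$ is joined
to $1$ by a rational curve over $L$, then
$N_{L/K}(\mu(g))\in\mu(G(K))$.

\subsection{The Proof of Purity}

Let $t\in S(K)$. Over the strict henselization of $R_v$, the rule
$\chi\mapsto v(\chi(t))$ defines a Galois invariant cocharacter of $S$. We
regard it as a cocharacter $\ord_v(t)$ of $S_{k(v)}$. It vanishes for
almost all $v$. If it vanishes for all $v$, then $t\in S(R)$, because $R$
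is normal.

\step{I} Let $\mathcal O$ be the completion of $R_v$, with uniformizer
$\varpi$. By the Cartan decomposition \cite{AHH}, each $g\in G(K)$ lies in
$G(\mathcal O)\lambda(\varpi)G(\mathcal O)$ for some cocharacter $\lambda$
of $G_{\mathcal O}$. So the hypothesis gives $\ord_v(t)=\mu\circ\lambda$
for a cocharacter $\lambda$ of $G_{k(v)}$. It is now enough to find, for
given $v$ and $\lambda$, an element of $\mu(G(K))$ whose order is
$\mu\circ\lambda$ at $v$ and zero at all other primes of height one.

\step{II} The conjugacy classes of cocharacters of $G$ are represented by
a disjoint union of finite \'etale $R$-schemes. Let $\Spec R'$ be the
connected component containing the class of $\lambda$, and let $K'$ be its
function field. This class is a point $v'$ over $v$ with $k(v')=k(v)$. The
tautological class over $R'$ determines a cocharacter $\nu$ of $S_{R'}$,
whose value at $v'$ is $\mu\circ\lambda$. It also determines a type of
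parabolic subgroups. Let $P\to\Spec R'$ be the scheme of parabolic
subgroups of that type. It is smooth and projective over $R$, say of
relative dimension $n$.

Let $L$ be a field over $R'$. The class contains a cocharacter defined
over $L$ if and only if $P(L)\ne\varnothing$. Indeed, given a parabolic
subgroup of this type and a Levi subgroup of it, exactly one cocharacter
in the class is central in the Levi subgroup and defines the parabolic.

\step{III} In particular, $P$ has a $k(v')$-point over $v'$. Its closure
$\Gamma$ has codimension $n+1$ in $P$. By part (b) of the Moving Lemma,
$[\Gamma]=\sum\operatorname{div}(\phi_j)$, where $\phi_j$ is a nonzero
rational function on an integral subscheme $W_j\subset P$ of codimension
$n$. Push this equality forward to $\Spec R'$. Only the $W_j$ which
dominate $\Spec R'$ contribute, and their function fields $L_j$ are finite
over $K'$. We get
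$$\operatorname{div}(f)=[v'],\qquad f=\prod\nolimits_j N_{L_j/K'}(\phi_j).$$
By step II the class contains a cocharacter $\lambda_j$ over $L_j$. The
element $\lambda_j(\phi_j)$ is joined to $1$ by the curve $\lambda_j$. So
the norm principle gives
$$N_{K'/K}(\nu(f))=\prod\nolimits_j N_{L_j/K}\,\mu(\lambda_j(\phi_j))
\in\mu(G(K)).$$
Since $R'/R$ is \'etale and $k(v')=k(v)$, this element has order
$\mu\circ\lambda$ at $v$ and order zero elsewhere. \qed

\subsection{The Proof of Theorem B}

If $R$ contains a field, the torsor is trivial \cite{FP,Pa1}. So let $K$
have characteristic $0$, and let $E$ be a generically trivial $G$-torsor.

\step{I} Embed the kernel $N$ of
$\operatorname{rad}(G)\times G^{sc}\to G$ in a quasi-trivial torus $Z$,
and put $G_1=(\operatorname{rad}(G)\times G^{sc}\times Z)/N$. This is a
central extension of $G$ by $Z$, with derived group $G^{sc}$. The
obstruction to lifting $E$ to $G_1$ lies in $H^2(R,Z)$. This group injects
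into $H^2(K,Z)$, by Grothendieck's theorem on the Brauer group of a
regular scheme \cite{Gr}. So $E$ lifts to a $G_1$-torsor $E_1$. Since
$H^1(K,Z)=0$, there is a point $s\in E_1(K)$.

\step{II} Let $\mu\colon G_1\to S=G_1/G^{sc}$ be the projection. The
$S$-torsor $E_1/G^{sc}$ is generically trivial, hence trivial \cite{CTS}.
So there is a $\mu$-equivariant morphism $m\colon E_1\to S$. The
conjecture holds over discrete valuation rings \cite{Gu1}, so
$E_1(R_v)\neq\varnothing$ for every prime $v$ of height one. Hence
$m(s)\in S(R_v)\,\mu(G_1(K))$ for all such $v$.

By Purity, $m(s)=t_0\,\mu(g)$ with $t_0\in S(R)$ and $g\in G_1(K)$. The
fibre $m^{-1}(t_0)$ is a $G^{sc}$-torsor which induces $E$, and it has the
$K$-point $sg^{-1}$. \qed

\section{The Case of an Arbitrary Regular Local Ring}

By a theorem of Popescu \cite{Po1}, every regular local ring $R$ is a
filtered direct limit of regular local rings $R_\alpha$ of arithmetic
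type. After localizing, we may assume that the maps $R_\alpha\to R$ are
local. Finitely presented data over $K$ are defined over some $R[1/f]$,
and hence over some $R_\alpha[1/f_\alpha]$ with $f_\alpha\ne0$.

For Corollary~\ref{index}, the pair $(P,U)$ descends to some $R_\alpha$. A
closed point of $P_K$ of degree $d$ gives a morphism to $P$ from a finite
free $R_\alpha[1/f_\alpha]$-scheme of rank $d$, for large $\alpha$. So a
zero-cycle of any given degree exists already over the field of fractions
of $R_\alpha$. We apply the corollary there and extend scalars to $R$. The
proofs of section 2 and of Corollary~\ref{quad} then work for every $R$.

For Theorems B and C, descend the group, the torsor and its generic
trivialization. For Theorem C, descend also the decomposition of the
Dynkin scheme and a Borel subgroup of $G''_K$. The conclusion over
$R_\alpha$ implies the one over $R$. Corollary~\ref{cases} follows from
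Theorem C as before.

For Purity, choose finitely many nonzero $f_i\in R$ with no common prime
factor such that $t\in S(R[1/f_i])\,\mu(G(K))$ for each $i$. Descend these
decompositions to some $R_\alpha$. The lifts of the $f_i$ have no common
prime factor, because $R_\alpha\to R$ is local. So the hypothesis of the
theorem holds over $R_\alpha$, and the conclusion extends to $R$.

\end{document}
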